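\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[a4paper,hscale=0.72,vscale=0.75,centering]{geometry}
\usepackage{amssymb}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}
\title[Stochastic wave equations without strong solutions]{Non-existence
of strong solutions for supercritical stochastic wave equations}
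\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing wave equation with an odd supercritical power
and additive Wiener noise, on a bounded domain of $\R^3$, has no strong
solution (in the probabilistic sense) satisfying the energy inequality,
even locally in time, for a dense set of deterministic data of finite
energy. Weak solutions exist. They stay random as the noise tends to zero,
and for non-degenerate noise they are locally unique in law.
\end{abstract}

\maketitle

\section{Introduction}
This paper shows that the stochastic wave equation
\begin{equation}\label{eq:w}
\partial_t^2u-\Delta u+u^p=\dot W
\end{equation}
on a bounded domain $D\subset\R^3$, with Dirichlet boundary conditions, can
have probabilistically weak solutions and no strong ones. Here $p\ge7$ is
an odd integer, so that the equation is defocusing and
energy-supercritical, and $W$ is a spatially regular Wiener process. For a
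dense set of deterministic data, no solution obeying the energy inequality
is a function of the noise on any time interval, however short. There is no
external force: only the initial datum is special.

Marinelli and Quer-Sardanyons \cite{MQS} constructed weak solutions with an
arbitrary everywhere defined maximal monotone graph in place of $u^p$, and
with martingale noise. See Ondrej\'at \cite{Ond} for Wiener noise and
polynomial growth. Both proofs use compactness and change the probability
space. Well-posedness, which holds for slowly growing nonlinearities
\cite{Chow}, was left open in \cite{MQS}. For the deterministic
supercritical equation one knows weak-strong uniqueness \cite{Str},
instability of the flow \cite{Leb,IMM} and, in higher dimensions, blow-up
(see \cite{CIP} and its references). The non-uniqueness theorem of
\cite{QZ} concerns derivative nonlinearities below the energy class. These
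results leave two hopes: that noise restores well-posedness, or at least
that some better construction selects a solution adapted to the noise. Our
theorem rules out both. It is a statement about \emph{all} weak solutions
with the given datum, so an example of non-uniqueness would not imply it.

Stochastic differential equations without strong solutions go back to
Tanaka, Tsirelson \cite{Tsi} and Barlow \cite{Bar}. The closest earlier
result we know is due to Hess-Childs and Rowan \cite{HCR}, who build a rough
time-dependent drift in the plane for which an equation with additive noise
has a unique weak solution and no strong one. For the Navier-Stokes
equations the existence of strong solutions was asked by Flandoli
\cite{Fla}. Such solutions exist outside the Leray class \cite{HZZ}, and
with a suitable force Leray solutions are not unique in law \cite{BJLZ}.
Randomness that survives the zero-noise limit is called spontaneous
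stochasticity. Mailybaev and Raibekas \cite{MR} prove it for a model that
iterates a chaotic map across scales, and our mechanism is related to
theirs and to Tsirelson's.

The proof runs as follows. A cloud of tiny free waves acts on slowly
varying solutions as an instantaneous nonnegative potential, much like the
``strange term'' of Cioranescu and Murat \cite{CM}. With such potentials and
Huygens' principle we make the equation iterate any given analytic map of
the plane. This uses the approximation argument of \cite{LLPS}. The idea of
programming a PDE is from Tao \cite{Tao}, and waves are viewed as neural
networks in \cite{HWMF}. Iterating angle doubling near an attracting circle
gives a \emph{block}: a solution that stays bounded under perturbations but
is exponentially sensitive to them. The datum is a sum of blocks at
lacunary scales (cf.\ \cite{CP}), each of which reads the output of the
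previous, smaller one. The gaps between scales allow us to control every
weak solution, by combining the relative energy of \cite{Str} with a
feedback on the low modes. With Girsanov's theorem this feedback also gives
uniqueness in law, as in the generalized couplings of \cite{GMR,KS}.

Section \ref{sec:main} fixes the notation and states the result.
Section \ref{sec:aux}, which is deterministic, constructs the blocks.
Section \ref{sec:proof} assembles them and proves the theorem.

\section{Main result}\label{sec:main}
\subsection{Notation and preliminaries}
Throughout, $p\ge7$ is odd, $f(u)=u^p$ and $a=2/(p-1)\le1/3$. The domain
$D$ is bounded and smooth and contains the origin. We write
$\Box=\partial_t^2-\Delta$, $\partial=(\partial_t,\nabla)$,
$\ch^k=\operatorname{dom}(-\Delta)^{k/2}$ for the Dirichlet Laplacian, and
$\mathcal X=(H^1_0\cap L^{p+1})\times L^2$ for the energy space. Let
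$\cw_t$ be the space of continuous paths $W:[0,t]\to\ch^3$ with $W(0)=0$,
with the supremum norm $\|W\|_t$. The solution of $\Box Z=\dot W$ with zero
data is
\[
Z_W(t)=\int_0^t\cos\big((t-s)\sqrt{-\Delta}\big)W(s)\,ds,
\]
and $W\mapsto Z_W$ is bounded from $\cw_t$ to
$C([0,t];\ch^3)\cap C^1([0,t];\ch^2)$. A \emph{free wave} is a real solution
of $\Box h=0$ on $\R^{1+3}$ with data in $C_c^\infty$.

A real random variable is \emph{$(\gamma,\ell)$-spread} if its law dominates
$1-\gamma$ times a finite convex combination of uniform laws on intervals of
length at least $\ell$. It then falls in any given interval $I$ with
probability at most $\gamma+|I|/\ell$.

\subsection{Main result}
\begin{defi}\label{def:sol}
Let $(u_0,v_0)\in\mathcal X$ and $T>0$. A \emph{weak solution} of
\eqref{eq:w} consists of a stochastic basis with filtration
$(\mathcal F_t)$, an $\ch^3$-valued $(\mathcal F_t)$-Wiener process $W$ with
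the prescribed law, a stopping time $\zeta\le T$ and an adapted process $u$
on $[0,\zeta]$ such that the following holds almost surely, with $Z=Z_W$.
The pair $(u,\partial_tu)$ is weakly continuous in $\mathcal X$ and starts
from $(u_0,v_0)$, the equation $\Box(u-Z)+f(u)=0$ holds in distributions,
and
\begin{equation}\label{eq:en}
E(t):=\int_D\frac{|\partial(u-Z)|^2}2+\frac{u^{p+1}}{p+1}
\le E(0)+\int_0^t\!\!\int_Df(u)\,\partial_tZ,\qquad t\le\zeta.
\end{equation}
The solution is \emph{strong} if $u$ is adapted to the completed filtration
of $W$ and $\zeta$ is a stopping time of that filtration.
\end{defi}

By It\^o's formula, \eqref{eq:en} is the usual almost sure energy
inequality: the energy of $u$ increases by at most
$\int_0^t\langle\partial_tu,dW\rangle+\frac12\E\|W(t)\|_{L^2}^2$. The
construction of \cite{MQS} yields solutions of this kind, as we check in
Section \ref{ssec:prep}.

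\begin{prop}\label{prop:ex}
For all $(u_0,v_0)\in\mathcal X$ and $T>0$ there is a weak solution with
$\zeta=T$.
\end{prop}

\begin{thm}\label{thm:main}
There is a dense set of data $(u_0,v_0)\in\mathcal X$, smooth away from the
origin, for each of which there is $T>0$ with the following properties. Let
$W$ be any $\ch^3$-valued Wiener process whose value at $x=0$ is not
identically zero.
\begin{itemize}
\item[(i)] For all $t\in(0,T]$ and $\gamma>0$ there is $c>0$ such that
\[
\P\big(\zeta\ge t,\ \|u-\Psi(W)\|_{L^1([0,t]\times D)}\le c\big)\le\gamma
\]
for every $\varepsilon\in(0,1]$, every weak solution driven by
$\varepsilon W$ and every Borel map $\Psi:\cw_T\to L^1([0,t]\times D)$.
\item[(ii)] Equation \eqref{eq:w} has no strong solution with
$\P(\zeta>0)>0$.
\item[(iii)] Suppose that the Cameron-Martin space of $W(T)$ contains
$\ch^k$ for some $k$. Then, for each $t\le T$, the law of $(u,W)|_{[0,t]}$
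restricted to the event $\{\|W\|_t<1\}$ is the same for all weak solutions
with $\zeta=T$.
\end{itemize}
\end{thm}

\begin{rmk}
Parts (i) and (ii) apply to a single Brownian motion times a function of
$x$ that is nonzero at the origin. All three parts apply to the covariance
$(-\Delta)^{-5}$. By the Yamada-Watanabe argument, pathwise uniqueness
fails. Since $c$ does not depend on $\varepsilon$, taking $\Psi$ constant
shows that, for solutions with $\zeta=T$, every limit point in
$C([0,T];L^2)$ of the laws of $u$ as $\varepsilon\to0$ has no atoms. The
data belong to $H^s\times H^{s-1}$ for all $s$ below the scaling exponent
$3/2-a$. We make no claim about smooth data, or about solutions that
violate \eqref{eq:en}.
\end{rmk}

\section{Auxiliary results}\label{sec:aux}
\subsection{The retarded potential}
Points of $\R^{1+3}$ are denoted by $z=(t,x)$ or $y$. For Borel $F$ put
\[
\G F(t,x)=\frac1{4\pi}\int_{\R^3}\frac{F(t-|x-x'|,x')}{|x-x'|}\,dx'.
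\]
Functions given on a subset are extended by zero, and identities hold at
every point. For a function $V$ on $\R^3$, $\G(V\delta_0)(t,x)$ is $t_+$
times the mean of $V$ over the sphere of radius $t$ about $x$. The operator
$\G$ is positive, and $\G F(z)$ involves only the backward light cone of $z$
(Huygens' principle). Consider a bounded subset of $\{t\ge0\}$ containing
the causal past, in $\{t\ge0\}$, of each of its points. On such a set the
equation $u=g-\G f(u)$ has at most one bounded complex solution, and
uniformly bounded solutions depend holomorphically on $g$. Both facts follow
from Picard iteration over short time steps.

\begin{lemma}\label{lem:G}
\emph{(a)} If $I$ is a closed interval, $\omega=1+|x|+\dist(t,I)$ and $k>3$,
then $\G\omega^{-k}\le C_k\omega^{-1}$.

\emph{(b)} One has $\G(V\G F)(z)=\int k_V(z,y)F(y)\,dy$. Here $k_V(z,y)=0$
unless $z-y=(s,\xi)$ with $s>|\xi|$, in which case
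$k_V(z,y)=(8\pi)^{-1}\avg_{\Sigma(y,z)}V$. The surface $\Sigma(y,z)$ is the
intersection of the two light cones, and the average is over uniform
$\theta\in S^2$ in the parametrization
\begin{equation}\label{eq:sphere}
\frac{y+z}2+\frac12\Big(\xi\cdot\theta,\ s'\theta
+\frac{(\xi\cdot\theta)\xi}{s+s'}\Big),\qquad s'=\sqrt{s^2-|\xi|^2}.
\end{equation}

\emph{(c)} For $t\ge0$,
$\G1_{\{t\ge0,\,|t-|x||\le\delta\}}\le\delta(t+|x|)$.
\end{lemma}
\begin{proof}
(a) Let $d=1+(\dist(t,I)-|x|)_+$. On the backward cone of $(t,x)$ we have
$2\omega\ge d+|x'|$, and
$\int(d+|x'|)^{-k}|x-x'|^{-1}dx'\lesssim(d+|x|)^{-1}$.
(b) For $\xi=0$ this is a direct computation, and the general case follows
by Lorentz invariance.
(c) For radial $F$, $\G F(t,x)=(2|x|)^{-1}\iint rF(s,r)\,ds\,dr$ over a
region in which $s+r$ lies in an interval of length at most $2|x|$ and
$r\le t+|x|$.
\end{proof}

By \eqref{eq:sphere}, time is uniformly distributed on $\Sigma(y,z)$ over an
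interval of length $|\xi|$. So if $\xi\ne0$ and $\Sigma(y,z)$ meets
$\{t=0\}$ in a circle $S$ of positive radius, then
\begin{equation}\label{eq:circle}
k_{V\delta_0}(z,y)=(8\pi|\xi|)^{-1}\avg_SV.
\end{equation}
If moreover $\xi$ is parallel to no coordinate axis, we call the pair
$(y,z)$ \emph{regular}.

\subsection{Free waves that act as potentials}
\begin{lemma}\label{lem:cloud}
Let $0\le V\in C_c(\R^3)$, and let $\mathcal K$ be a compact set of regular
pairs. For small $\rho>0$ there are $\tau=\tau(\rho)\to0$, independent of
$V$, and free waves $h$ with data supported within $o(1)$ of $\supp V$, such
that $h^\inn=h1_{|t|\le\tau}$ and $\mu=p(h^\inn)^{p-1}$ satisfy, as
$\rho\to0$,
\begin{itemize}
\item[(a)] $\int\mu\to\int V$ and
$\sup_{\mathcal K}|k_\mu-k_{V\delta_0}|\to0$;
\item[(b)] $\sup\,\langle t\rangle^{2/3}
\big(|\G\mu-\G(V\delta_0)|+|\G(h^\inn)^p|\big)\to0$;
\item[(c)] $\int_{\tau<|t|<1}\|h(t)\|_\infty^p\,dt\to0$ and
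$\sup_{|t|\ge1/2}|t|^{2/3}|h|\to0$.
\end{itemize}
\end{lemma}
We call $h$, or a time translate of it, a \emph{cloud} for $V$.
\begin{proof}
Fix $\vartheta\in(1/(p-3),2/p)$ and set $A=\rho^{-\vartheta}$,
$\ell^3=A^{p-1}\rho^4$ and $\tau=\ell/|\log\rho|$. Each of
\begin{equation}\label{eq:small}
\ell,\quad\rho/\ell,\quad A\rho,\quad A\ell^3\rho^{-2},\quad
A^2\rho^3\ell^{-3},\quad(A\rho)^p\ell^{1-p}
\end{equation}
is a positive power of $\rho$. For the last one the exponent is
$(4-p+\vartheta(p^2-5p+1))/3>(2p-11)/(3p-9)$. Let $\varphi$ be a free wave
with data in the unit ball and $p\int\varphi^{p-1}=1$. It is
$O(\langle z\rangle^{-1})$ and supported in $||x|-|t||\le1$. Divide $\R^3$
into the cubes of the lattice $\ell\mathbb Z^3$, with centres $\bar x_i$.
Let $x_i$ be uniform in the concentric cube of side $\ell-4\tau$ and let
$\varsigma_i$ be symmetric signs, all independent. Put
\[
h=\sum_ih_i,\qquad
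h_i=\varsigma_iAV(\bar x_i)^{1/(p-1)}\varphi\big(t/\rho,(x-x_i)/\rho\big).
\]
We show that $h$ works with probability tending to one. For $|t|\le\tau$ the
$h_i$ have disjoint supports, so
\[
\mu=\sum_iV(\bar x_i)\ell^3\psi(t,x-x_i),\qquad
\psi=p\rho^{-4}\varphi^{p-1}(\cdot/\rho)1_{|t|\le\tau}.
\]
The function $\psi$ is an approximate identity with
$\int|t|\psi\lesssim\rho$. In particular $\int\mu\to\int V$.

We have $\E\mu=\psi*(V_\rho\delta_0)$, where $V_\rho$ is bounded and
$V_\rho-V\to0$ uniformly off the set of points having a coordinate within
$2\tau$ of $\ell\mathbb Z$. Consider the spheres with radius in a compact
subset of $(0,\infty)$, and the circles coming from a small neighbourhood of
$\mathcal K$. On each of them every coordinate has a uniform or an arcsine
law, with density bounded in $L^{3/2}$. The exceptional set therefore has
uniformly small mean measure on them. Since also
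$\G(V_\rho\delta_0)\lesssim\min(|t|,|t|^{-1})$, the assertions on $k_\mu$
and $\G\mu$ hold for their expectations.

For the fluctuations we use Bernstein's inequality: if the $Y_i$ are
independent, $|Y_i|\le M$ and $\sum\E Y_i^2\le S^2$, then
$|\sum(Y_i-\E Y_i)|\le(M+S)\log^2\rho$ outside an event of probability
smaller than any power of $\rho$. The functions to be estimated have
Lipschitz constants at most $\rho^{-C}$. Those in (b) and (c) vanish for
$|x|\ge|t|+C$ and are bounded by $\rho^{-C}/|t|$, which suffices when $|t|$
exceeds a large power of $1/\rho$. By a union bound it is thus enough to
bound $M$ and $S$ at a fixed point.

The summands $Y_i\ge0$ of $\G\mu$ satisfy
$Y_i\lesssim\ell^3\rho^{-1}(\rho+|t|)^{-1}$ by Lemma \ref{lem:G}(a), and
$\sum\E Y_i\lesssim\min(\rho+|t|,\langle t\rangle^{-1})$. Hence
\[
M\lesssim\ell^3\rho^{-2}\langle t\rangle^{-1},\qquad
S^2\lesssim\ell^3\rho^{-1}\langle t\rangle^{-2}.
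\]
The summands of $\G(h^\inn)^p$ are centred and bounded by $CAY_i$. The
summands of $k_\mu$ are nonnegative and $O(\ell^3\rho^{-2})$, and their
expectations have a bounded sum. In view of \eqref{eq:small}, and of
$A^2\ell^3\rho^{-1}=A\rho\cdot A\ell^3\rho^{-2}$, this proves (a) and (b).

Finally let $|t|>\tau$. The $h_i(t,x)$ are centred and $O(A\rho/|t|)$, and
the expected number of nonzero ones is $O(\ell^{-3}\rho\min(t^2,1))$. Thus
\[
|h|\lesssim\big(A\rho|t|^{-1}
+(A^2\rho^3\ell^{-3})^{1/2}\langle t\rangle^{-1}\big)\log^2\rho,
\]
and (c) follows from \eqref{eq:small}.
\end{proof}

\subsection{Iterating a map with the wave equation}
Let $L$ be large, $n\ge3$, $t_i=(i+3)L$ for $0\le i\le n$, and $R\ge2t_n$.
Let $\be=(1,1,1)/\sqrt3$ and $x_*=\be/200$. Define
\begin{gather*}
\Gamma=\{t\ge0,\ t+|x|\le R\},\qquad Q=\Gamma\cap\{t\le|x|+2L\},\\
U=\{|t-t_0|\le2,\ |x-Lx_*|\le5\},\\
\varpi=1+\frac{|x|+(t-t_n)_+}L,\qquad
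\|e\|=\sup_\Gamma\varpi^{2/3}|e|.
\end{gather*}
Split $\Gamma$ into slabs $\Gamma^0,\dots,\Gamma^n$ by cutting at the times
$t_i+3L/4$, $0\le i<n$. For a free wave $H$ and a number $\kappa>0$, both to
be chosen, we study
\begin{equation}\label{eq:block}
u=H+e-\G f(u)\quad\text{on }\Gamma.
\end{equation}
We call the complex Borel function $e$ the \emph{input}, and
$M(e)=\kappa^{-1}\int_\Gamma f(u)$ the \emph{output}. An input \emph{has
value} $s\in\C$, $|s|\le2$, if $\|e\|\le L^{-4}$ and
$|L^{9/2}e-\kappa s|\le L^{-1/4}$ on $U$. It is \emph{small} if it is real
and $\|e\|\le L^{-5}$. A \emph{direction} is a real function $e_*$ with
$\|e_*\|\le L^{-17/4}$ and $|L^{9/2}e_*-\kappa|\le L^{-1/3}$ on $U$. If $e$
is small and $e_*$ is a direction, then $e+se_*$ has value $s$.

\begin{prop}\label{prop:sim}
Let $P_1,P_2:\C^2\to\C^2$ be entire and real on $\R^2$, put $P_i=P_2$ for
$i\ge2$, and let $\eta\in(0,1)$. There is $\kappa>0$ such that for every
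large $L$ there are free waves $H=H^n$, and a constant $C$ independent of
$n$ and $R$, with the following properties.
\begin{itemize}
\item[(a)] $H$ is a sum of at most $Cn$ time translates of members of a
fixed finite set of free waves. Its data at $t=0$ are supported in
$L\le|x|\le t_n+L$, and $|H|\le C\varpi^{-1}$ for $t\ge0$.
\item[(b)] To an input with value $s$ one can attach
$X_1,\dots,X_n\in\C^2$ such that, whenever $0\le i\le n$ and
$|X_1|,\dots,|X_i|\le10$, the solution exists on
$\Gamma^0\cup\dots\cup\Gamma^i$, satisfies $|u|\le C\varpi^{-2/3}$ there,
and
\[
|X_1-(s,0)|\le\eta,\qquad|X_{i+1}-P_i(X_i)|\le\eta\quad(1\le i<n).
\]
Moreover $\kappa^{-1}\int_{\Gamma^i}f(u)$ is the sum of a number independent
of $e$ and a number $I_i$, where $|I_0|\le C$, $|I_i|\le\eta$ for $0<i<n$,
and $|I_n-X_n^1|\le\eta$. Under the same condition $X_{i+1}$ and $I_i$ are
holomorphic in $e$, and real for real $e$.
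\item[(c)] For a small input the solution exists on $Q$ and satisfies
$|u|\le L^{-3}\varpi^{-2/3}$ there. Moreover
$k_{f'(u)}(\cdot,0)=\lambda e_*$ for a direction $e_*$ and a number
$\lambda\in[C^{-1},C]$.
\end{itemize}
\end{prop}
\begin{proof}
The wave $H$ will consist of \emph{nodes}, which amplify the field they
receive and apply a nonlinear function $\sigma$ to it, and of \emph{relays},
which carry weighted sums from one layer of nodes to the next.

\smallskip\noindent\emph{Step 1. The function $\sigma$.}
Fix a smooth $\chi\ge0$ supported in the unit ball with $\int\chi=1$. Put
$\phi_0=\G(\chi\delta_0)$ and $\omega_0=1+|t|+|x|$. Take $C_0\ge1$ such that
$\phi_0$ and $\G\omega_0^{-2p/3}$ are at most $C_0\omega_0^{-1}$. Take $c_0$
so small that $c_1=2C_0c_0$ satisfies $pC_0c_1^{p-1}\le1/4$. For
$|c|\le c_0$ the equation $\Phi_c=c\phi_0-\G f(\Phi_c)$ is solved, by
contraction, in the ball $|\Phi_c|\le c_1\omega_0^{-2/3}$. Since $2p/3>4$,
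\[
\sigma(c)=c-\int f(\Phi_c)=c+O(c^p)
\]
is well defined. It is holomorphic, odd, and real for real $c$. It is not a
polynomial. Indeed $\Phi_c=\sum_k(-1)^kc^{1+k(p-1)}\Phi^{(k)}$ with
$\Phi^{(0)}=\phi_0$ and $\Phi^{(k+1)}\ge\G(\phi_0^{p-1}\Phi^{(k)})\ge0$. So
every $\Phi^{(k)}$ is positive where $\phi_0$ is, and every coefficient of
$\sigma$ of order $p+k(p-1)$ is nonzero.

Difference quotients of $\sigma(\ba\cdot X+b)$ with respect to
$\ba\in\R^2$, at $\ba=0$, approximate each monomial in $X$ times a
derivative of $\sigma$ at $b$. This derivative is nonzero for a suitable
small real $b$. Hence there are finitely many real $\ba_\beta$, $b_\beta$,
$\bv_{i,\beta}$ such that, for $|X|\le10$ and $i=1,2$,
\[
|\ba_\beta\cdot X+b_\beta|\le\frac{c_0}4,\qquad
\Big|\sum_\beta\bv_{i,\beta}\,\sigma(\ba_\beta\cdot X+b_\beta)-P_i(X)\Big|
\le\frac\eta2.
\]
As $\sigma$ is odd, we may assume $\ba_\beta^1\ge0$. Put
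$\bv_{i,\beta}=\bv_{2,\beta}$ for $i\ge2$. Fix $\kappa\le c_0/40$ such that
$|\sigma(\kappa s)/\kappa-s|\le\eta/2$ for $|s|\le10$.

\smallskip\noindent\emph{Step 2. Definition of $H$.}
Each node $\nu$ belongs to a layer $i\in\{0,\dots,n\}$ and has a sign
$\varsigma_\nu$. Layer $i$, for $0<i<n$, contains for each $\beta$ two
\emph{twin} nodes of opposite signs, with
$(\ba_\nu,b_\nu,\bv_\nu)=(\ba_\beta,b_\beta,\bv_{i,\beta})$. Layers $0$ and
$n$ contain one positive node each, with $b_\nu=0$. We put
$\bv_\nu=(1/\kappa,0)$ in layer $0$ and $\ba_\nu=(\kappa,0)$ in layer $n$.
For $\nu'$ in layer $i$ and $\nu$ in layer $i+1$ let
$K_{\nu\nu'}=(\varsigma_{\nu'}\ba_\nu\cdot\bv_{\nu'})_+$. If twins carry
equal numbers $c_{\nu'}$, then
\begin{equation}\label{eq:twins}
\sum_{\nu'}K_{\nu\nu'}\varsigma_{\nu'}\sigma(c_{\nu'})
=\ba_\nu\cdot\sum_{\varsigma_{\nu'}=1}\bv_{\nu'}\sigma(c_{\nu'}).
\end{equation}

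A node $\nu$ of layer $i$ sits at $z_\nu=(t_i,x_\nu)$, where
$x_\nu=(-1)^id_\nu L\be$. The numbers $d_\nu\in(0,1/100)$ are distinct
within a layer and depend only on $(\beta,\varsigma_\nu)$, and $d_\nu=1/200$
in layers $0$ and $n$. The gain of the node is $G_\nu=L^{9/2}$ in layer $0$
and $G_\nu=L^{7/2}$ otherwise. Put $\omega_\nu=\omega_0(\cdot-z_\nu)$ and
\[
U_\nu=\{|t-t_i|\le2,\ |x-x_\nu|\le5\},\qquad
B_\nu=\{t\ge t_i,\ t-t_i+|x-x_\nu|\le\kappa_1L\}.
\]
Here $\kappa_1<1/200$ is independent of $L$, and so small that the sets
$U_\nu\cup B_\nu$ of one layer are spacelike to each other. We also require
that pairs of points from such sets in consecutive layers, with time
measured from $t_i+L/2$ and after division by $L$, lie in a fixed compact
set of regular pairs.

For $\nu'$ in layer $i$ and $\nu$ in layer $i+1$ consider the circle
$S_{\nu\nu'}=\{|x-x_\nu/L|=|x-x_{\nu'}/L|=1/2\}$. These circles are coaxial.
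The centre determines $d_\nu-d_{\nu'}$ and the radius determines
$d_\nu+d_{\nu'}$, so they are disjoint. Fix a unit vector $\be'\perp\be$.
All the circles pass within $1/100$ of $\be'/2$. Hence there is a continuous
$V_i\ge0$, supported in $B(\be'/2,1/50)$, with
\[
\big(8\pi(d_\nu+d_{\nu'})\big)^{-1}\avg_{S_{\nu\nu'}}V_i=K_{\nu\nu'}
\quad\text{for all }\nu,\nu'.
\]
Let $H^c$ be the sum of the following clouds, all with the same $\rho$:
\begin{itemize}
\item for each node, a \emph{main} cloud for $G_\nu\chi(\cdot-x_\nu)$ at
time $t_i$;
\item for each negative node, an \emph{inverting} cloud for
$\chi_1(\cdot-x_\nu)$ at time $t_i-1$, where $\chi_1\ge0$ is smooth, equals
$2$ on $B(0,3)$ and is supported in $B(0,4)$;
\item for each $i<n$, a \emph{relay} cloud for $L^{-5/2}V_i(\cdot/L)$ at
time $t_i+L/2$.
\end{itemize}
Let $\mu_\nu$ be the sum of the potentials $\mu$ of the clouds of the node
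$\nu$. Let $\mu^i$ be that of the $i$-th relay, and from now on let $\mu$ be
the sum of them all. A light ray joining two different members of the list
``layer $0$, relay $0$, layer $1$, relay $1$, \dots'' can only join
consecutive ones.

Finally put $H=H^c+b$, where
$b=L^{-7/2}\sum_{i=0}^n\mathfrak b_i((t-t_i)/L,x/L)$. Each $\mathfrak b_i$
is a free wave with data in $B(0,1/10)$ that equals $b_\nu$ near
$(0,x_\nu/L)$ for all nodes $\nu$ of layer $i$. For $\mathfrak b_0$ we take
data $(0,\chi_2)$, where $\chi_2\ge0$ is nonzero, radial about $x_*$ and
zero near $x_*$. Then $\mathfrak b_0\ne0$ on the backward light cone of
$(0,x_*)$ for $t\le-1/10$. Only finitely many different waves are needed,
and (a) follows from Huygens' principle.

Below, $o_\rho$ denotes quantities that tend to zero with $\rho$ for fixed
$L$, uniformly in $n$. We choose $\rho$ so that they are all less than
$L^{-10}$. The symbols $O$ and $o$ then refer to $L\to\infty$, uniformly in
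$n$, $R$ and the input.

\smallskip\noindent\emph{Step 3. Expansion of the nonlinearity.}
Let $H^\inn$ be the sum of the parts $h^\inn$ of the clouds. By Lemma
\ref{lem:cloud}(c),
\[
|H^c-H^\inn|\le o_\rho\varpi^{-2/3}+\sum_{t'}g(t-t')1_{|x|\le3L/5}.
\]
Here $t'$ runs over the times of the clouds, $g$ vanishes outside
$\{\tau<|t|<1/2\}$, and $\|g\|_{L^p}=o_\rho$. The last sum vanishes on
$\supp H^\inn$ and on $Q$. Expand the power and use
$|h|^k\le\delta h^{p-1}+C_\delta$ for $1\le k\le p-2$. For
$|w|\le2\varpi^{-2/3}$ we get
\begin{gather*}
f(H^c+w)=(H^\inn)^p+\mu w+f(w)+\mathcal R,\\
|\mathcal R|\le o_\rho(\mu+\varpi^{-2p/3})
+\sum_{t'}g_1(t-t')1_{|x|\le3L/5},
\end{gather*}
with $g_1$ supported in $[-1/2,1/2]$ and $\|g_1\|_{L^1}=o_\rho$. The fields
radiated from different layers and relays lie in shells with bounded
overlap. Lemmas \ref{lem:G}(a) and \ref{lem:cloud}(b) therefore give
\begin{equation}\label{eq:rem}
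\begin{gathered}
|\G((H^\inn)^p+\mathcal R)|\le o_\rho\varpi^{-2/3},\qquad
\int_{\Gamma^i}|\mathcal R|=o_\rho,\\
\sum_i\G\mu^i=O(L^{-3/2}\varpi^{-2/3}).
\end{gathered}
\end{equation}

\smallskip\noindent\emph{Step 4. A truncated equation.}
Let $\Theta=c_0/G_\nu$ on $\supp\mu_\nu$, $\Theta=c_1\omega_\nu^{-2/3}$ on
the rest of $B_\nu$, and $\Theta=KL^{-1}\varpi^{-2/3}$ elsewhere, with $K$
to be fixed. Let $\hat w$ be the nearest point to $w$ in the disc of radius
$\Theta$. The Volterra equation $w=b+e-\G f(H^c+\hat w)$ has a Lipschitz
nonlinearity, hence a unique solution on $\Gamma$. As long as $\hat w=w$,
the function $u=H^c+w$ solves \eqref{eq:block}. Put
$F_\nu=\mu_\nu\hat w+1_{B_\nu}f(\hat w)$. Since $2-p\le-5$, Lemma
\ref{lem:G}(a) and \eqref{eq:rem} give
\begin{equation}\label{eq:wrep}
w=b+e-\sum_\nu\G F_\nu-\sum_i\G(\mu^i\hat w)+O(L^{-5}\varpi^{-2/3}).
\end{equation}
By Lemma \ref{lem:cloud}(b) and the choice of $c_1$,
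\[
|\G F_\nu|\le\tfrac34c_1\omega_\nu^{-1}+o_\rho\omega_\nu^{-2/3},
\]
and $\G F_\nu=O(L^{-7/2})$ before the time of the node. Outside the sets
$B_\nu$, the first sum in \eqref{eq:wrep} is therefore at most
$K_0L^{-1}\varpi^{-2/3}$, with $K_0$ independent of $K$. In $B_\nu$ only the
term $\G F_\nu$ of that sum is present. All other terms of \eqref{eq:wrep}
are $O(L^{-5/2}\varpi^{-2/3})$. Taking $K=2K_0$, we conclude that $\hat w=w$
outside the supports of the $\mu_\nu$.

\smallskip\noindent\emph{Step 5. The nodes.}
Set $c_\nu=\kappa s$ in layer $0$. In the other layers set
$c_\nu=b_\nu+\sum_{\nu'}K_{\nu\nu'}\int F_{\nu'}$, which is the same for
twins. We claim that
\begin{equation}\label{eq:recv}
G_\nu(w+\G F_\nu)=c_\nu+o(1)\quad\text{on }U_\nu.
\end{equation}
In layer $0$ this is immediate from \eqref{eq:wrep}. Let $\nu$ be in layer
$i+1$. On $\supp\mu^i$ we have $\G\mu^i=o_\rho$, so there
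$w=-\sum_{\nu'}\G F_{\nu'}+O(L^{-7/2})$, the sum being over layer $i$.
Insert this in \eqref{eq:wrep} and use \eqref{eq:rem}. For $z\in U_\nu$ we
get
\[
w+\G F_\nu=L^{-7/2}b_\nu
+\sum_{\nu'}\int k_{\mu^i}(z,y)F_{\nu'}(y)\,dy+O(L^{-4}).
\]
By Lemma \ref{lem:cloud}(a) and \eqref{eq:circle}, $L^{7/2}k_{\mu^i}(z,y)$
is bounded on $\supp F_{\nu'}$. It equals $K_{\nu\nu'}+o(1)$ where
$\omega_{\nu'}(y)\le\sqrt L$. Also $\int|F_{\nu'}|=O(1)$, and the region
$\omega_{\nu'}>\sqrt L$ contributes $o(1)$ to this integral. This proves
\eqref{eq:recv}.

Suppose now that $|c_\nu|\le c_0/2$. The field that a cloud creates on its
own support is $o_\rho$. So $G_\nu w=c_\nu+o(1)$ on the support of an
inverting potential. On the support of the main potential, the inverting
one contributes $2c_\nu+o(1)$ to $G_\nu\G F_\nu$. Hence
$G_\nu w=\varsigma_\nu c_\nu+o(1)$ there, for both signs, and $\hat w=w$ on
$\supp\mu_\nu$. On $B_\nu$, with the origin moved to $z_\nu$, equation
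\eqref{eq:wrep} becomes
\[
w=-\varsigma_\nu c_\nu\phi_0-\G(1_{B_\nu}f(w))+o(1)\omega_0^{-2/3}.
\]
The contraction of Step 1 gives
$w=-\Phi_{\varsigma_\nu c_\nu}+o(1)\omega_0^{-2/3}$ on $B_\nu$, whence
\begin{equation}\label{eq:emit}
\int F_\nu=\varsigma_\nu\sigma(c_\nu)+o(1).
\end{equation}

Define $X_{i+1}=\sum\bv_\nu\int F_\nu$, summing over the positive nodes of
layer $i$. If $|c_\nu|\le c_0/2$ in layer $i$, then \eqref{eq:twins} and
\eqref{eq:emit} give $c_\nu=\ba_\nu\cdot X_{i+1}+b_\nu+o(1)$ in layer $i+1$.
So $|c_\nu|\le c_0/2$ there if $|X_{i+1}|\le10$. The error terms are created
anew in each layer and do not accumulate. By induction and Step 1 we obtain
the existence of $u$, its bound, and the estimates on the $X_i$ in (b).

Let $I_i=\kappa^{-1}\int_{\Gamma^i}(f(u)-(H^\inn)^p)$. The relay contributes
$O(L^{1/2}L^{-1})$ to the integral, and $f(w)$ outside the $B_\nu$
contributes $O(L^{4-p})$. Thus
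$\kappa I_i=\sum_\nu\varsigma_\nu\sigma(c_\nu)+o(1)$, summed over layer $i$.
Twins cancel, and the bounds on $I_i$ follow. Holomorphy holds because the
truncation is inactive. This proves (b).

\smallskip\noindent\emph{Step 6. Proof of} (c).
The set $Q$ contains its own past and meets no node or relay. By
\eqref{eq:wrep}, for a small input $u=b+O(L^{-5}\varpi^{-2/3})$ on $Q$. In
particular $|u|\lesssim L^{-7/2}\varpi^{-2/3}$ there. The surface
$\Sigma(0,z)$ lies in the cone $\{t=|x|\}$. Time is uniform on it in
$[(t-|x|)/2,(t+|x|)/2]$, so
$\avg_{\Sigma(0,z)}\varpi^{-4}\lesssim\varpi(z)^{-1}$. Hence
$L^{7(p-1)/2}k_{f'(u)}(z,0)=O(\varpi(z)^{-1})$. For $z\in U$ this quantity
equals $k_0+O(1/L)$, where $k_0>0$ is independent of $L$ by the choice of
$\mathfrak b_0$. Multiplying it by $\kappa L^{-9/2}/k_0$ gives a direction.
\end{proof}

\subsection{A chaotic block}
From now on $P_1(X)=(\cos X^1,\sin X^1)$ and
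\[
P_2(X)=\big(2-(X^1)^2-(X^2)^2\big)\big((X^1)^2-(X^2)^2,\ 2X^1X^2\big).
\]
In the coordinates $X=q(\cos\theta,\sin\theta)$, with $q$ and $\theta$
complex, $P_2$ is the map $(q,\theta)\mapsto(1-(1-q^2)^2,2\theta)$.

\begin{prop}\label{prop:chaos}
Given $\eta_1\in(0,1)$, one can fix $\eta$ and $L$ so that the following
holds for all large $n$, with $C$ independent of $n$ and $R$. Let $e$ be
small and let $e_*$ be a direction.
\begin{itemize}
\item[(a)] For $s\in[-1/2,1/2]$ the solution with input $e+se_*$ exists on
$\Gamma$, and $|u|\le C\varpi^{-2/3}$.
\item[(b)] $|M(e')-M(e'')|\le2^{(1+\eta_1)n}\|e'-e''\|$ for real $e',e''$ of
norm at most $L^{-5}/2$.
\item[(c)] If $S$ is uniform on a subinterval of $[-1/2,1/2]$ of length at
least $2^{-(1-\eta_1)n}$, then $M(e+Se_*)$ is $(C\gamma,\gamma^3)$-spread
for every $\gamma\in(0,1/C)$.
\end{itemize}
\end{prop}
\begin{proof}
The constants in $O(\eta)$ are absolute in this proof. For an input with
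value $s$, Proposition \ref{prop:sim} gives
$X_i=q_i(\cos\theta_i,\sin\theta_i)$ for $i\ge2$, with
\begin{equation}\label{eq:double}
q_i=1+O(\eta),\qquad\theta_2=s+O(\eta),\qquad
\theta_{i+1}=2\theta_i+O(\eta).
\end{equation}
This holds as long as the preceding angles satisfy
$|\operatorname{Im}\theta_l|\le1$. The errors in $q_i$ do not accumulate,
because $P_2$ contracts $q-1$ quadratically. For real inputs all angles are
real, which proves (a).

For (b) consider the inputs $e'+sd$ with $\|d\|=L^{-5}/2$, $d$ real and
$s\in\C$, $|s|<1$. They all have value $0$. We claim that
$|\theta_i(s)-\theta_i(0)|\le1$ for $|s|<\Lambda^{2-i}$, with a suitable
$\Lambda=2+O(\eta)$. If this holds up to $i$, Schwarz's lemma gives
$|\theta_i(s)-\theta_i(0)|\le1/\Lambda$ for $|s|<\Lambda^{1-i}$, and
\eqref{eq:double} gives the claim for $i+1$. So $M$ is holomorphic for
$|s|<\Lambda^{-n}$, with oscillation at most $Cn$. Cauchy's estimate,
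integrated along the segment from $e'$ to $e''$, proves (b) for small $\eta$
and large $n$.

For (c) regard $\theta_i$, $I_i$ and $M$ as functions of $s$, the input
being $e+se_*$. Fix $s_0\in[-1/2,1/2]$, and let $\Delta_i$ be the unit disc
centred at $\theta_i(s_0)$. We construct holomorphic $\psi_i$ on $\Delta_i$
with $\theta_i\circ\psi_i=\mathrm{id}$ and $\psi_i(\theta_i(s_0))=s_0$. For
$i=2$ this follows from Rouch\'e's theorem. Given $\psi_i$, the function
$\theta_{i+1}\circ\psi_i$ equals $2\theta+O(\eta)$ on $\Delta_i$. By
Rouch\'e's theorem again it has an inverse $g_i$ on $\Delta_{i+1}$. This
inverse maps centre to centre, has derivative $1/2+O(\eta)$ there, and takes
values within $2/3$ of the centre of $\Delta_i$. Put
$\psi_{i+1}=\psi_i\circ g_i$. Along $\psi_{i+1}$ the earlier angles stay in
their discs, so the induction continues.

It follows that $\theta_n'(s_0)\ge\frac12(2-O(\eta))^{n-2}$. Since $\psi_n$
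is univalent, Bieberbach's inequality gives $|\psi_n''|\le4|\psi_n'|$ at the
centre. As $s_0$ is arbitrary, $\theta_n(S)$ has a density whose logarithm
is $4$-Lipschitz, on an interval of length at least $2\pi$.

By Schwarz's lemma, $I_i\circ\psi_n$ has oscillation $O(\eta)(2/3)^{n-i}$ on
$\Delta_n$ for $2\le i<n$, and at most $C(2/3)^n$ for $i=0,1$. Hence
$\mathcal M=M\circ\psi_n$ equals a constant plus $\cos\theta+O(\eta)$ on
$\Delta_n$. On the real axis we may therefore assume
\[
|\mathcal M'+\sin\theta|\le1/10,\qquad|\mathcal M''+\cos\theta|\le1/10.
\]
Divide the range of $\theta_n(S)$ into intervals of length between
$2\gamma^2$ and $4\gamma^2$. The set $\{|\mathcal M'|\le\gamma\}$ consists
of at most one interval of length $O(\gamma)$ near each multiple of $\pi$.
So the intervals meeting it have total probability $O(\gamma)$. On each of
the others, both the density and $\mathcal M'$ are constant up to a factor
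$1+O(\gamma)$, and the image under $\mathcal M$ has length at least
$\gamma^3$. This proves (c).
\end{proof}

The last lemma of this section replaces an input that passes by before the
nodes act with the field that it scatters.

\begin{lemma}\label{lem:early}
Let $e^\circ$, $e$, $\phi$ be real and of norm at most $L^{-5}/2$, with
$\phi=0$ outside $Q$. Let $u^\circ$ and $u$ be the solutions with inputs
$e^\circ$ and $e+\phi$. Then $u-\phi$ is the solution with input
\[
e-\G(f'(u^\circ)\phi)+e',\qquad
|e'|\le C\sup_\Gamma(|\phi|+|e-e^\circ|)\,\G|\phi|,
\]
and the outputs of $u$ and $u-\phi$ differ by at most $C\int|\phi|$.
\end{lemma}
\begin{proof}
Proposition \ref{prop:sim}(c) and Lemma \ref{lem:G}(a) give
\begin{equation}\label{eq:Q}
\G\big(1_Q|f'(u)|+1_Q|f'(u^\circ)|\big)\le L^{-15}\varpi^{-1}.
\end{equation}
Hence $|u-u^\circ|\le2\sup|e+\phi-e^\circ|$ on $Q$. The function $u-\phi$
solves \eqref{eq:block} with input $e-\G(f(u)-f(u-\phi))$, and
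$f(u)-f(u-\phi)$ vanishes where $\phi$ does. Now apply Taylor's formula.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\subsection{Some preparations}\label{ssec:prep}
\begin{proof}[Proof of Proposition \ref{prop:ex}]
As in \cite{MQS}, let $u_\lambda$ solve the equation with the Yosida
approximation $f_\lambda$ of $f$. Let $j_\lambda$ be the primitive of
$f_\lambda$ vanishing at $0$. Then \eqref{eq:en} holds with equality for
$f_\lambda$ and $j_\lambda$, and
$|f_\lambda(u)|^{1+1/p}\le(p+1)j_\lambda(u)\le u^{p+1}$. By Gronwall's
lemma, the energy and the $L^{1+1/p}$ norm of $f_\lambda(u_\lambda)$ are
bounded in terms of $\|W\|_T$ and the datum. So $(u_\lambda,W)$ is tight in
$C([0,T];L^2)\times\cw_T$. On a Skorokhod representation of a convergent
subsequence, $f_\lambda(u_\lambda)\to f(u)$ in $L^1$ almost surely, and
\eqref{eq:en} follows by lower semicontinuity. The independence of the
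increments of $W$ from the past of $(u_\lambda,W)$ passes to the limit.
\end{proof}

We now define the data. Take $\bar u_0,\bar v_0\in C_c^\infty(D\setminus
\{0\})$; such pairs are dense in $\mathcal X$. Let $C_Z$ bound $|Z_W|$ for
$t\le1$ and $\|W\|_t\le2$. Choose $T\le1$ so small that:
\begin{itemize}
\item the closed ball of radius $3T$ lies in $D$ and misses the supports of
$\bar u_0$ and $\bar v_0$;
\item the solution of \eqref{eq:w} with data $(\bar u_0,\bar v_0)$ exists in
$\ch^3\times\ch^2$ up to time $T$, with a uniform bound, for all paths with
$\|W\|_T\le2$;
\item on $\Gamma_0=\{0\le t\le T,\ t+|x|\le3T\}$ the equation $v=e-\G f(v)$
has a solution with $|v|\le C_Z+2$ whenever $|e|\le C_Z+1$.
\end{itemize}
Put $\alpha=a/4$ and apply Proposition \ref{prop:chaos} with
$\eta_1=\alpha/24$. For a small $r_1>0$ define
\begin{gather*}
r_{j+1}=\exp(-\log^2r_j),\qquad
n_j=\big\lceil(2-a+\alpha/2)\log_2(1/r_{j+1})\big\rceil,\qquad
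\delta_j=r_j^{1-4a/3},\\
\Gamma_j=\{t\ge0,\ t+|x|\le\delta_j\},\qquad
H_j=r_j^{-a}H^{n_j}(\cdot/r_j),\\
(u_0,v_0)=(\bar u_0,\bar v_0)+\sum_{j\ge1}(H_j,\partial_tH_j)(0).
\end{gather*}
Both $n_j$ and any fixed power of $1/r_{j-1}$ are $r_j^{-o(1)}$, where
$o(1)\to0$ as $r_j\to0$. We take $r_1$ so small that the finitely many
inequalities below that hold for small scales hold for all $j$. In
particular $\delta_1\le T$ and $3\delta_{j+1}\le Lr_j$, so that $H_j=0$ on
$\Gamma_{j+1}$.

By Proposition \ref{prop:sim}(a), the data of $H_j$ are supported in
$Lr_j\le|x|\le\delta_j$. They have energy at most $r_j^{1-2a-o(1)}$, and
norm at most $r_j^{3/2-a-s-o(1)}$ in $H^s\times H^{s-1}$ for $s\ge1$. Hence
$(u_0,v_0)$ is smooth off the origin and tends to $(\bar u_0,\bar v_0)$ in
$\mathcal X$ as $r_1\to0$. This gives the density.

The rescaling $g\mapsto r_j^ag(r_j\,\cdot)$ preserves the equation. It turns
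$\Gamma_j$ into the cone $\Gamma$ with $R=r_j^{-4a/3}$. We use it to
transfer the notions of Section \ref{sec:aux} to $\Gamma_j$, speaking of
\emph{block $j$}, and write $\varpi_j=\varpi(\cdot/r_j)$, $\|\cdot\|_j$ and
$M_j$. Then
\begin{equation}\label{eq:norm}
\|e\|_j\le Cr_j^{a/9}\sup_{\Gamma_j}|e|,\qquad
r_j^{-a}\varpi_j^{-1}\le Cr_j^{a/3}\ \text{ outside }\Gamma_j.
\end{equation}
With $r=r_{j+1}$, the choice of $n_j$ and Proposition \ref{prop:chaos} have
two consequences.
\begin{itemize}
\item[(A)] If two real inputs of block $j$, of norm at most $L^{-5}/2$,
differ by at most $r^{2-a+\alpha-o(1)}$, then their outputs differ by at
most $r^{\alpha/3}$.
\item[(B)] Proposition \ref{prop:chaos}(c) applies in block $j$ to intervals
of length $r^{2-a+o(1)}$.
\end{itemize}

Let the \emph{$J$-th truncated datum} be the one in which the sum is
restricted to $j\le J$.

\begin{lemma}\label{lem:smooth}
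Let $t\le T$ and let $W$ be a path with $\|W\|_t\le2$. Equation \eqref{eq:w}
with the $J$-th truncated datum has a unique solution $u=\cs_J(W)$ in
$C([0,t];\ch^3)\cap C^1([0,t];\ch^2)$, of norm at most $r_J^{-C}$. Put
$u_j=u1_{\Gamma_j\setminus\Gamma_{j+1}}$ for $0\le j<J$, and
$u_J=u1_{\Gamma_J}$. Then for $1\le j\le J$, up to time $t$,
\begin{equation}\label{eq:apriori}
|u_j|\le Cr_j^{-a}\varpi_j^{-2/3},\qquad
|\phi_j|\le Cr_j^{a/3}\ \text{ outside }\Gamma_j,
\end{equation}
where $\phi_j=H_j-\G f(u_j)$.
\end{lemma}
\begin{proof}
The problem is locally well posed, so a priori bounds suffice. Inputs are
extended by zero beyond the time of existence. On $\Gamma_j$ we have
$u=\sum_{j\le k\le J}H_k+Z_W-\G f(u)$. Hence $u_J$ is the solution of block
$J$ with input $Z_W$. For $j<J$, the function $u_j$ is the solution of block
$j$ with input
\begin{equation}\label{eq:ej}
e_j=1_{\Gamma_j\setminus\Gamma_{j+1}}\Big(Z_W+\sum_{j<k\le J}\phi_k\Big).
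\end{equation}
If \eqref{eq:apriori} holds for all $k>j$, then $|e_j|\le C_Z+1$, so $e_j$
is small by \eqref{eq:norm}. Proposition \ref{prop:chaos}(a) gives the bound
on $u_j$. Then $|\phi_j|\le Cr_j^{-a}\varpi_j^{-1}$ by Lemma \ref{lem:G}(a),
and \eqref{eq:norm} completes the downward induction.

On $\Gamma_0\setminus\Gamma_1$ the same argument and the choice of $T$ give
$|u|\le C_Z+2$. Outside $\Gamma_0$, by finite speed of propagation, $u$ is
the solution with data $(\bar u_0,\bar v_0)$. Thus
$\|u\|_\infty\le Cr_J^{-a}$. Now apply the linear energy estimate three
times, with $\|f(u)\|_{\ch^k}\le C\|u\|_\infty^{p-1}\|u\|_{\ch^k}$ for
$k=0,1,2$.
\end{proof}

The next result is what gives us control of all weak solutions.

\begin{prop}\label{prop:nudge}
Let $u$ be a weak solution with datum $(u_0,v_0)$, and let
$T_W=\zeta\wedge\inf\{t:\|W\|_t\ge1\}$. For every $k\ge3$ and all
$J\ge J_0(k)$ there is an adapted continuous process $g$ such that
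$\tilde W=W+\int_0^{\cdot\wedge T_W}g$ satisfies
\[
\|g(t)\|_{\ch^k}+\|u(t)-\cs_J(\tilde W)(t)\|_{L^2}\le r_{J+1}^{1/9},
\qquad t\le T_W.
\]
\end{prop}
\begin{proof}
Let $\Pi$ be the spectral projection of $\sqrt{-\Delta}$ onto $[0,N]$. Let
$\bar u$ be the local solution in $\ch^3\times\ch^2$, with the $J$-th
truncated datum, of
\[
\Box\bar u+f(\bar u)=\dot W+g,\qquad g=N^2\Pi w,\qquad w=u-\bar u.
\]
It is adapted. As long as $t\le T_W$ and $\|\int_0^\cdot g\|_t\le1$, we have
$\bar u=\cs_J(\tilde W)$ and $|\bar u|+|\partial_t\bar u|\le r_J^{-C}$. Put
\[
\mathcal E=\frac12\|\partial w\|_{L^2}^2+\frac{N^2}2\|\Pi w\|_{L^2}^2
+\int_D\Big(\frac{u^{p+1}-\bar u^{p+1}}{p+1}-f(\bar u)w\Big).
\]
Add \eqref{eq:en} to the corresponding identity for $\bar u$. Subtract the
identity for $\int\partial(u-Z_W)\cdot\partial(\bar u-Z_W)$, which holds
because $\partial_t(\bar u-Z_W)$ is continuous with values in $\ch^2$.
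Finally subtract the increment of
$\int(2\bar u^{p+1}/(p+1)+f(\bar u)w)$. The terms containing $Z_W$ cancel,
and $\int g\,\partial_tw$ is the derivative of the second term of
$\mathcal E$. We obtain
\[
\mathcal E(t)\le\mathcal E(0)+\int_0^t\!\!\int_D
\big(f(u)-f(\bar u)-f'(\bar u)w\big)\partial_t\bar u.
\]
We have $\int w^2\le2N^{-2}\mathcal E$ and
$\int w^{p+1}\lesssim\mathcal E$. H\"older's inequality then gives
$\int|w|^p\lesssim N^{-a}\mathcal E$. The bracket is
$O(|\bar u|^{p-2}w^2+|w|^p)$, so the inner integral is at most
$r_J^{-C'}N^{-a}\mathcal E$. Choose $N=r_J^{-C'/a}$. By Gronwall's lemma,
\[
\mathcal E(t)\le3\mathcal E(0)\le r_{J+1}^{1-2a-o(1)}\le r_{J+1}^{1/3-o(1)}.
\]
Since $\|g\|_{\ch^k}\le N^{k+1}\sqrt{2\mathcal E}$ and $N=r_{J+1}^{-o(1)}$,
the asserted bounds hold. In particular $\bar u$ continues up to time $T_W$.
\end{proof}

\subsection{From one block to the next}
Let $f_j$ be a bounded Lipschitz function that agrees with $f$ on the range
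allowed by \eqref{eq:apriori}, and put
\[
m_j(u)=\kappa^{-1}r_j^{a-2}\int_{\Gamma_j\setminus\Gamma_{j+1}}f_j(u).
\]
This is a Lipschitz function on $L^1([0,\delta_j]\times D)$. For
$u=\cs_J(W)$ and $j<J$ it equals $M_j(e_j)$, with $e_j$ as in \eqref{eq:ej}.
In particular $|m_j(u)|\le Cn_j$.

\begin{lemma}\label{lem:trans}
Let $k<J$, $r=r_{k+1}$ and $\|W^\circ\|_{\delta_k}\le1$. There are a
direction $e_*$ of block $k$ and numbers $|s_k|\le r$ and
$\lambda_k=r^{2-a+o(1)}$, depending only on $k$, $J$ and $W^\circ$, with the
following property. If $\|W-W^\circ\|_{\delta_k}\le r^3$, $u=\cs_{J+1}(W)$
and $|\hat m-m_{k+1}(u)|\le r^\alpha$, then
\[
\big|m_k(u)-M_k\big(Z_{W^\circ}+(s_k+\lambda_k\hat m)e_*\big)\big|
\le r_k^\alpha.
\]
\end{lemma}
\begin{proof}
Write $X\lessapprox Y$ for $X\le r^{-o(1)}Y$. Powers of $r_k$ are absorbed
by this notation, so that $\|\cdot\|_k$ and the supremum norm on $\Gamma_k$
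are interchangeable. Put $\delta=\delta_{k+1}$ and $u^\circ=\cs_k(W^\circ)$.
On $\Gamma_k$ this is the solution of block $k$ with input $Z_{W^\circ}$. By
Lemma \ref{lem:smooth} its Lipschitz norm is $\lessapprox1$. Let $\chi_3$ be
smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$, and set
\[
F=f(u^\circ)1_{\Gamma_{k+1}}
+\sum_{l=k+1}^{J+1}\Big(\Box\big(\chi_3(t/r_l)H_l\big)-f(u_l)\Big).
\]
This function is supported in $\Gamma_{k+1}$. By \eqref{eq:apriori} and
$\delta^4\le r^{2-a}$,
\begin{equation}\label{eq:F}
\int|F|\lessapprox r^{2-a},\qquad
\int F=c^\circ-\kappa r^{2-a}m_{k+1}(u)+O(r^3),
\end{equation}
where $|c^\circ|\lessapprox r^{2-a}$ and $c^\circ$ does not depend on $W$.

Consider the function equal to $u^\circ$ on $\Gamma_{k+1}$ and to $u$
elsewhere. It is the solution of block $k$ with input
\[
Z_{W^\circ}+O(r^3)+\phi,\qquad\phi=1_{\Gamma_{k+1}^c}\G F,
\]
and its output differs from $m_k(u)$ by $\lessapprox\delta^4$. The function
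$\phi$ is supported in $|t-|x||\le\delta$. It satisfies
$|\phi|\lessapprox r^{a/3}$ by \eqref{eq:apriori}, and
$\G|\phi|\le\G\G|F|\le\int|F|$ by Lemma \ref{lem:G}(b). By Lemma
\ref{lem:early} we may replace the input with
\[
Z_{W^\circ}-\G(f'(u^\circ)\phi)+O(r^{2-a+\alpha}),
\]
changing the output by at most $r$.

Put $\mathsf k=k_{f'(u^\circ)}$. If $t-|x|>3\delta$, the backward cone of
$z$ misses $\Gamma_{k+1}$, so that
$\G(f'(u^\circ)\phi)(z)=\int\mathsf k(z,y)F(y)\,dy$. The parametrization
\eqref{eq:sphere} is H\"older continuous of order $1/2$ in $y$. Hence
$|\mathsf k(z,y)-\mathsf k(z,0)|\lessapprox\sqrt\delta\le r^{a/3}$ for such
$z$ and $y\in\Gamma_{k+1}$. If $t-|x|<-3\delta$, both
$\G(f'(u^\circ)\phi)$ and $\mathsf k(\cdot,0)$ vanish. The input is
therefore
\[
Z_{W^\circ}-\mathsf k(\cdot,0)\int F+\phi'+O(r^{2-a+\alpha}),
\]
where $\phi'$ is supported in $|t-|x||\le3\delta$ and
$|\phi'|\lessapprox r^{2-a}$. By Lemma \ref{lem:G}(c),
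$\G|\phi'|\lessapprox\delta r^{2-a}$. A second application of Lemma
\ref{lem:early} thus removes $\phi'$, again changing the output by at most
$r$.

By Proposition \ref{prop:sim}(c), $\mathsf k(\cdot,0)$ is $r^{o(1)}$ times a
direction $e_*$. By \eqref{eq:F} the input is now
$Z_{W^\circ}+(s_k+\lambda_k\hat m)e_*+O(r^{2-a+\alpha-o(1)})$, with $s_k$
and $\lambda_k$ as stated. We conclude by (A), since $r^{\alpha/3}$ is much
smaller than $r_k^\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We begin with (i), and write $W$ for $\varepsilon W$. Fix $j$ with
$\delta_j\le t$, and put $\gamma_k=1/|\log r_k|$, so that
$\sum_{k\ge j}\gamma_k\le2\gamma_j$. Let $J>j$ be large, depending on the
noise, and put $r=r_{J+1}$. Let $\tilde W$ and $\bar u=\cs_{J+1}(\tilde W)$
be given by Proposition \ref{prop:nudge}, with $k=3$ and $J+1$ in place of
$J$. Thus $\|\tilde W-W\|_T\le r^3$. We isolate a minute part of the noise
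and show that it suffices to spread out $m_j(\bar u)$.

\smallskip\noindent\emph{Step 1. Splitting the noise.}
Let $B(t)=W(t,0)$ and $\mathsf w=\E[W(T)B(T)]/\E B(T)^2\in\ch^3$. Then
$\mathsf w(0)=1$, and $W-\mathsf wB$ is independent of $B$. Take
$\chi_4\in C_c^\infty(2,4)$ with $0\le\chi_4\le1$ and $\chi_4=1$ near $3$.
Put $\chi^J(t)=\chi_4(t/(Lr_J))$ and
\[
\xi=\int(\chi^J)''\,dB\Big/\int|(\chi^J)''|^2\,dt.
\]
This is a centred Gaussian variable with variance comparable to $r_J^3$. It
is independent of $\mathcal F_{\delta_{J+1}}$ and
$W-\xi\,\mathsf w(\chi^J)'$ jointly. Write $\xi=\xi^\circ+\xi'$ with
$\xi^\circ\in r^{2-a}\mathbb Z$ and $0\le\xi'<r^{2-a}$, and put
\[
W^\circ=W-\xi'\mathsf w(\chi^J)',\qquad
\mathcal A=\mathcal F_{\delta_{J+1}}\vee\sigma(W^\circ,\xi^\circ).
\]
Then $\|W-W^\circ\|_T+\|\tilde W-W^\circ\|_T\le r$. The event
\[
\Omega^\circ=\{\|W^\circ\|_{\delta_j}\le1,\ |\xi^\circ|\le1,\
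T_W>\delta_{J+1}\}
\]
belongs to $\mathcal A$. On it, the conditional density of $\xi'$ given
$\mathcal A$ is constant on $[0,r^{2-a})$ up to a factor $1+O(r)$.

\smallskip\noindent\emph{Step 2. Block $J$.}
The path $\mathsf w(\chi^J)'$ generates the wave $\mathsf w\chi^J+Y$, where
$\Box Y=\chi^J\Delta\mathsf w$. Hence
$\|Y\|_\infty\lesssim\|Y\|_{\ch^2}\lesssim r_J$. On
$\Omega^\circ\cap\{T_W\ge\delta_j\}$, the input \eqref{eq:ej} of block $J$
for $\bar u$ is
\[
e^\circ+\xi'(\mathsf w\chi^J+Y)+O(r^3),\qquad
e^\circ=1_{\Gamma_J\setminus\Gamma_{J+1}}(Z_{W^\circ}+\phi_{J+1}).
\]
The function $\phi_{J+1}$ depends only on $\bar u$ restricted to
$\Gamma_{J+1}$. So $e^\circ$ is $\mathcal A$-measurable, and it is defined
and small on all of $\Omega^\circ$. Let $u^\circ$ be the solution of block
$J$ with input $e^\circ$. Apply Lemma \ref{lem:early} with
$\phi=\xi'\mathsf w\chi^J1_{|x|>2Lr_J}$. It replaces the input with
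$e^\circ+\xi'\tilde e+O(r^{3-o(1)})$, where
\[
\tilde e=\mathsf w\chi^J1_{|x|\le2Lr_J}+Y
-\G\big(f'(u^\circ)\mathsf w\chi^J1_{|x|>2Lr_J}\big),
\]
and changes the output by at most $r$. As $J\to\infty$, both
$\mathsf w-1$ and $\varpi_J^{2/3}Y$ tend to zero uniformly on $\Gamma_J$.
Together with \eqref{eq:Q}, this shows that $\kappa L^{-9/2}r_J^{-a}\tilde e$
is a direction of block $J$. It is $\mathcal A$-measurable.

On $\Omega^\circ$ define $\hat m_J=M_J(e^\circ+\xi'\tilde e)$. By (B) it is
$(C\gamma_J,\gamma_J^3)$-spread conditionally on $\mathcal A$. By (A),
$|m_J(\bar u)-\hat m_J|\le r_J^\alpha$ on
$\Omega^\circ\cap\{T_W\ge\delta_j\}$.

\smallskip\noindent\emph{Step 3. The larger blocks.}
For $k=J-1,\dots,j$ define on $\Omega^\circ$
\[
\hat m_k=M_k\big(Z_{W^\circ}+(s_k+\lambda_k\hat m_{k+1})e_*\big),
\]
with the $\mathcal A$-measurable objects of Lemma \ref{lem:trans}. Since
$|\hat m_{k+1}|\le Cn_{k+1}$, the coefficient of $e_*$ is $O(r_{k+1})$. The
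lemma applies to $\tilde W$, because
$\|\tilde W-W^\circ\|_T\le r_{J+1}\le r_{k+1}^3$. By induction,
\begin{equation}\label{eq:close}
|m_j(\bar u)-\hat m_j|\le r_j^\alpha\quad\text{on }
\Omega^\circ\cap\{T_W\ge\delta_j\}.
\end{equation}
We have $\lambda_k\gamma_{k+1}^3=r_{k+1}^{2-a+o(1)}$. So (B) applies to each
uniform component of the law of $s_k+\lambda_k\hat m_{k+1}$. Summing the
losses $C\gamma_k$, we find that on $\Omega^\circ$, conditionally on
$\mathcal A$,
\begin{equation}\label{eq:spread}
\hat m_j\text{ is }(C\gamma_j,\gamma_j^3)\text{-spread},
\end{equation}
with $C$ independent of $j$, $J$ and the noise.

\smallskip\noindent\emph{Step 4. Conclusion of} (i).
Let $c$ be $r_j$ divided by the Lipschitz constant of $m_j$, and let $A$ be
the event in (i). Choose a continuous $\psi:\cw_T\to\R$ with
$\P(|m_j(\Psi(W))-\psi(W)|>r_j)\le\gamma_j$. As $J\to\infty$,
$\psi(W^\circ)\to\psi(W)$ almost surely. On $\{T_W\ge\delta_j\}$ we also
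have $m_j(\bar u)\to m_j(u)$, by Proposition \ref{prop:nudge}. Consider the
event $A\cap\{\|W\|_{\delta_j}\le1/2\}$, on which $T_W\ge\delta_j$. Outside
a part of it of probability at most $\gamma_j+o(1)$, the event
$\Omega^\circ$ occurs and, by \eqref{eq:close},
\[
|\hat m_j-\psi(W^\circ)|\le5r_j^\alpha.
\]
The variable $\psi(W^\circ)$ is $\mathcal A$-measurable. Using
\eqref{eq:spread} and letting $J\to\infty$, we get
\[
\P(A)\le\P(\|W\|_{\delta_j}>1/2)+C\gamma_j+10r_j^\alpha\gamma_j^{-3}.
\]
The right-hand side tends to zero as $j\to\infty$, uniformly in
$\varepsilon\le1$, and $c$ depends only on $j$. This proves (i).

\smallskip\noindent\emph{Proof of} (ii).
For a strong solution, $1_{\{\zeta\ge t\}}u|_{[0,t]}$ is almost surely a
Borel function of $W$. By (i), $\P(\zeta\ge t)\le\gamma$ for all $t>0$ and
$\gamma>0$.

\smallskip\noindent\emph{Proof of} (iii).
We may assume $k\ge3$. By the closed graph theorem, $\ch^k$ embeds
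continuously in the Cameron-Martin space. Let $\tilde W$ be given by
Proposition \ref{prop:nudge} for this $k$. By Girsanov's theorem and
Pinsker's inequality, the laws of $\tilde W$ and $W$ are at total variation
distance $O(r_{J+1}^{1/9})$. Let $\Phi$ be a bounded Lipschitz function on
$L^2([0,t]\times D)\times\cw_t$ that vanishes when $\|W\|_t\ge1-\delta$, for
some $\delta>0$. Then, as $J\to\infty$,
\[
\E\,\Phi(u,W)=\E\,\Phi(\cs_J(\tilde W),\tilde W)+o(1)
=\E\,\Phi(\cs_J(W),W)+o(1).
\]
The last expectation depends only on the law of $W$. Such functions $\Phi$
determine the law of $(u,W)$ on $\{\|W\|_t<1\}$, and the proof is
complete.\qed

\end{document}
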